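\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Boundary rigidity for gas giants]{Boundary rigidity for gas giants and asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A metric on a compact manifold-with-boundary that blows up conformally like $x^{-\alpha}$, where $x$ defines the boundary, is a gas giant metric if $0<\alpha<2$. Asymptotically hyperbolic metrics correspond to $\alpha=2$. In dimension $n\geq3$, and for all $\alpha\in(0,2]$, we prove that the (renormalized) distances between boundary points near a given point determine a smooth metric of this kind near that point. No curvature, evenness, analyticity, or conformal assumption is made. We deduce that the lens data determine the whole manifold if it carries a strictly convex function, and that simply connected manifolds of nonpositive curvature are boundary rigid among all manifolds of the class. The proof combines a scale-invariant Carleman estimate for the X-ray transform with a Moser iteration in the Carleman parameter.
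\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $n\geq 3$ whose boundary has defining function $x$. We consider metrics $g=\overline g/x^\alpha$ on the interior $M^\circ$, with $\overline g$ a smooth metric on $M$. For $\alpha\in(0,2)$ these are the \emph{gas giant metrics} of \cite{dHIKM}, whose geodesics are the acoustic rays in a planet with vanishing sound speed at its surface. For $\alpha=2$ we require $|dx|_{\overline g}=1$ on $\partial M$, and $g$ is \emph{asymptotically hyperbolic}. The basic inverse problem in both settings is boundary rigidity: do the travel times between boundary points determine $g$? For a planet, this is seismic tomography. For $\alpha=2$, where the travel times must be renormalized, the question comes from holography \cite{PR} and was formulated mathematically in \cite{GGSU}.

In \cite{GGSU}, it was shown that the renormalized lengths of geodesics determine the Taylor series of an asymptotically hyperbolic metric at $\partial M$, and deformation rigidity was proved for non-trapping metrics of nonpositive curvature. Rigidity theorems have been obtained for analytic metrics \cite{GGSU} \cite{GGJ}, for negatively curved surfaces \cite{Lef}, and within a conformal class \cite{HM}. For gas giants, \cite{dHIKM} recovers a simple metric from the distances between interior points and boundary points, and \cite{IK} recovers the boundary values of a variable exponent $\alpha$. There are also injectivity theorems for the X-ray transform of functions \cite{dHIKM} and of one-forms \cite{IKS}. To our knowledge, boundary rigidity for general smooth metrics in dimension $n\geq3$ was open in both settings, even near the boundary.

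For metrics that are smooth up to a strictly convex boundary, Stefanov, Uhlmann, and Vasy \cite{SUV21} proved local boundary rigidity, and lens rigidity in the presence of a convex foliation. It is natural to apply their work to the truncations $M_\epsilon=\{x\geq\epsilon\}$, whose spectral theory as $\epsilon\to0$ is developed in \cite{dHIKM} \cite{Yin}. However, to pass from the travel times of $M$ to those of $M_\epsilon$, one must already know the metric on $\{x<\epsilon\}$. This region consists of infinitely many self-similar layers, and an estimate that loses derivatives in each layer is of no use. Even for the X-ray transform of functions, the local theorem of \cite{EG} needs the asymptotically hyperbolic metric to be even modulo $O(x^5)$.

In this paper, we recover the metric in this region, using only local data (Theorem \ref{thm_local}). In particular, two metrics with the same lens data have the same lens data after truncation. Together with \cite{SUV21}, this gives lens rigidity under a convex foliation condition (Theorem \ref{thm_lens}), which covers planets obeying the Herglotz condition, with no symmetry assumed. It also gives boundary rigidity of simply connected manifolds of nonpositive curvature (Theorem \ref{thm_distance}). In these theorems nothing is assumed about the topology, curvature, or geodesics of the competing manifold.

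There are two main steps. The first is a Carleman estimate for the X-ray transform of tensors in the normal gauge. Its weight is a power $x^{-\tau}$, localized in the boundary variables, and it is uniform with respect to the 0-metric $\overline g/x^2$. The use of a convex weight and of almost tangent geodesics comes from \cite{UV} \cite{SUV18}, and the parabolic scaling with a large parameter comes from \cite{Vas}. The estimate loses a fixed number of derivatives, but only once. The second step treats the nonlinearity. Interpolation makes such a loss harmless against a quadratic error, as in \cite{CDS} \cite{SU}. We observe that it then bounds the norm with parameter $\tau$ by a power of the norm with parameter $2\tau/3$. An iteration in the manner of Moser \cite{Mos} forces the difference of the metrics to vanish near the boundary.

The case $n=2$ and the question of stability are not treated. As in \cite{SUV21}, the global results need a convexity hypothesis on one of the two metrics.

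\section*{On artificial intelligence}

The arguments and text of this paper were produced by an AI model. They have not been checked by a human referee or a proof assistant.

\section{Boundary data}

Call a metric as above a metric \emph{of order $\alpha\in(0,2]$}, and set $\kappa=1-\alpha/2$. We use the following normal form.

\begin{lemma}\cite[Proposition 2]{dHIKM} \cite[Lemma 5.2]{GL}
There is a boundary-defining function $x$, a collar $[0,x_0)_x\times\partial M_y$, and a smooth family of metrics $h=h_x$ on $\partial M$ such that
\begin{equation}\label{eq_normal}
g=x^{-\alpha}(dx^2+h_x).
\end{equation}
\end{lemma}

For $\alpha=2$ the normal form depends on a choice of $h_0$ in its conformal class, and we fix any such choice. Let $r(x)=x^\kappa/\kappa$ if $\alpha<2$ and $r(x)=\log x$ if $\alpha=2$, so that $r$ is arclength along the vertical lines $y=\mathrm{const}$. By the triangle inequality,
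\[
d_\epsilon(y_-,y_+)=\dist_g\big((\epsilon,y_-),(\epsilon,y_+)\big)+2r(\epsilon)
\]
does not increase as $\epsilon\downarrow0$.

\begin{definition}
The \emph{boundary distance function} of $g$ is $d_g=\lim_{\epsilon\to0}d_\epsilon$.
\end{definition}

For $\alpha<2$ this is the travel time between boundary points. For $\alpha=2$ it is the renormalized distance.

Write covectors as $\xi\,dx+\eta\cdot dy$. We recall in Section \ref{sec_geodesics} that if a unit speed geodesic $\gamma$ runs from boundary to boundary, then $(y,\eta)$ has limits $(y_\pm,\eta_\pm)\in T^*\partial M$ at its ends, and that $L(\gamma)=\lim_{\epsilon\to0}\big(\mathrm{length}(\gamma\cap M_\epsilon)+2r(\epsilon)\big)$ exists.

\begin{definition}
The \emph{lens data} of $g$ is the set $\mathcal L_g$ of the tuples $(y_-,\eta_-,y_+,\eta_+,L)$ of all such geodesics. We call $g$ \emph{simple} if every geodesic runs from boundary to boundary and minimizes length between any two of its points, and $(y_-,\eta_-)\mapsto(y_-,y_+)$ is a local diffeomorphism.
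\end{definition}

Let $(M',g')$ be a second compact connected manifold with a metric of order $\alpha'\in(0,2]$, such that $\partial M'=\partial M$. Primes will denote objects associated to $g'$. We identify the two collars using the normal forms. Our results are as follows.

\begin{theorem}\label{thm_local}
Let $n\geq3$ and let $U\subset\partial M$ be open and nonempty. If $d_g=d_{g'}$ on $U\times U$, then $\alpha=\alpha'$ and $h=h'$ in a neighborhood of $\{0\}\times U$. Thus $g$ and $g'$ are isometric near $U$, by a map which is smooth up to $U$ and fixes it pointwise.
\end{theorem}

\begin{theorem}\label{thm_lens}
Let $n\geq 3$, and suppose $\mathcal L_g=\mathcal L_{g'}$, or only that $\mathcal L_g\subset\mathcal L_{g'}$.
\begin{enumerate}
\item Let $\varphi\in C^\infty(M^\circ)$ tend to $+\infty$ at $\partial M$. Suppose that, on $\{\varphi>t_0\}$, $d\varphi\neq0$ and the Hessian of $\varphi$ is positive definite on $\ker d\varphi$. Then there is an isometric embedding $\Psi:\{\varphi>t_0\}\to M'$ that extends smoothly to $\partial M$ as the identity.
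\item If moreover $\{\varphi\leq t_0\}$ is a point, then $\Psi$ extends to a diffeomorphism $M\to M'$ with $\Psi^*g'=g$. Such $\varphi,t_0$ exist whenever $(M^\circ,g)$ carries a smooth strictly convex function.
\end{enumerate}
\end{theorem}

Strict convexity always means that the Hessian, or the second fundamental form, is positive definite. Conjugate points are allowed in Theorem \ref{thm_lens}, and so are trapped geodesics in part (1).

\begin{theorem}\label{thm_distance}
Let $n\geq3$. Suppose $g$ is simple and carries a smooth strictly convex function. Both conditions hold if $M$ is simply connected and $g$ has nonpositive curvature. If $d_g=d_{g'}$, then there is a diffeomorphism $\Psi:M\to M'$, fixing $\partial M$ pointwise, with $\Psi^*g'=g$.
\end{theorem}

\section{Geodesics near the boundary}\label{sec_geodesics}

This section adapts \cite[\S2]{GGSU} and \cite[\S2]{dHIKM} to our needs.

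\subsection{The geodesic equations}

On the collar, let $G=x^{-2}(dx^2+h)$, so that $g=x^{2\kappa}G$. Let $\sigma$ and $t$ be arclength for $g$ and $G$, and let dots denote $t$-derivatives. On a geodesic that is not vertical, write
\[
x^{\alpha/2}\xi=\cos\theta,\qquad x^{\alpha/2}|\eta|_h=\sin\theta,\qquad \nu=\eta/|\eta|_h,
\]
with $\theta\in(0,\pi)$. Set $\beta=\frac12(\alpha+x\,\partial_xh^{ij}\nu_i\nu_j)$. Hamilton's equations for $\frac12x^\alpha(\xi^2+|\eta|_h^2)$ give
\begin{equation}\label{eq_flow}
\dot x=x\cos\theta,\quad \dot y=x\sin\theta\,\nu^\sharp,\quad \dot\theta=\beta\sin\theta,\quad \tfrac{d}{dt}\log|\eta|_h=(\beta-\tfrac\alpha2)\cos\theta .
\end{equation}
Shrink the collar so that $\beta\geq\alpha/4$. Then $x^{-\alpha}h_x$ decreases in $x$ and the $M_\epsilon$ are strictly convex. Hence any two points of $M_\epsilon$ are joined by a geodesic in $M_\epsilon$ that is minimizing in $M^\circ$.

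Under dilations about a boundary point, constant multiples of $g$ converge to $x^{-\alpha}(dx^2+dy^2)$, whose sectional curvatures lie between $-\frac\alpha2x^{-2\kappa}$ and $-\frac{\alpha^2}4x^{-2\kappa}$. So we may also assume that the curvature of $g$ is at most $-cx^{-2\kappa}<0$ in the collar.

By \eqref{eq_flow}, a geodesic in the collar with $\dot x\leq0$ tends to the boundary, and $|d\log|\eta|_h/dx|\leq C$ along it. Near the boundary we can use $x$ as a parameter:
\begin{equation}\label{eq_xflow}
\frac{d(y,\eta)}{dx}=\pm\frac{x^{\alpha/2}\big(\eta^\sharp,-\frac12\partial_y|\eta|_h^2\big)}{\sqrt{1-x^\alpha|\eta|_h^2}},\qquad \frac{d\sigma}{dx}=\pm\frac{x^{-\alpha/2}}{\sqrt{1-x^\alpha|\eta|_h^2}}.
\end{equation}
The first equation is continuous in $x\geq0$ and smooth in $(y,\eta)$, and the second reads $\pm d\sigma/dx=dr/dx+O(x^{\alpha/2})$. Therefore each $(y_-,\eta_-)\in T^*\partial M$ determines a unique incoming geodesic. If it exits, then $y_+,\eta_+,L$ exist and are smooth in $(y_-,\eta_-)$. The first variation formula on $M_\epsilon$ gives, in the limit,
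\begin{equation}\label{eq_firstvar}
dL=\eta_+\cdot dy_+-\eta_-\cdot dy_-.
\end{equation}
Also $y-y_\pm=O(x^{1+\alpha/2})$, so the geodesic crosses $\partial M_\epsilon$ within $g$-distance $O(\epsilon)$ of $(\epsilon,y_\pm)$.

\subsection{Short geodesics}

Put $\delta=|\eta_-|_{h_0}^{-2/\alpha}$. We call a geodesic \emph{short} if $\delta$ is sufficiently small.

\begin{lemma}\label{lem_short}
A short geodesic stays in the collar and satisfies
\begin{equation}\label{eq_short}
x=\delta(1+O(\delta))\sin^{2/\alpha}\theta,\qquad y=y_-+O(\delta),\qquad\nu=\nu_-+O(\delta).
\end{equation}
The map $(y_-,\eta_-)\mapsto(y_-,y_+)$ is a diffeomorphism from the short geodesics onto a neighborhood of the diagonal with the diagonal removed, and $d_g(y_-,y_+)=L$ there. Moreover, $d_g$ near any point of the diagonal determines $\alpha$.
\end{lemma}

\begin{proof}
Let $\mu=|\eta|_h^{-2/\alpha}$, so that $x=\mu\sin^{2/\alpha}\theta$. With $q=\beta^{-1}(\beta-\alpha/2)\cot\theta$, the geodesic equations become
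\begin{equation}\label{eq_thetaflow}
\frac{d\log\mu}{d\theta}=-\frac{2q}\alpha,\qquad\frac{dy}{d\theta}=\frac{x\nu^\sharp}\beta,\qquad\frac{d\nu}{d\theta}=-q\nu-\frac x{2\beta}\,\partial_yh^{ij}\nu_i\nu_j .
\end{equation}
Because $\alpha\leq2$, the function $x\cot\theta$ is continuous on $[0,\pi]$. So \eqref{eq_thetaflow} is continuous in $\theta\in[0,\pi]$ and smooth in the unknowns.

In the unknowns $\mu/\delta$, $Y=(y-y_-)/\delta$, and $\nu$, the system is smooth in $\delta$ down to $\delta=0$. There its solution has $\mu/\delta=1$, $\nu=\nu_-$, and $Y(\pi)=c_\alpha\nu_-^\sharp$ with $c_\alpha>0$. This proves \eqref{eq_short}. It also shows that $(y_-,\delta,\nu_-)\mapsto(y_-,y_+)$ lifts to a diffeomorphism onto a neighborhood of the front face of the blow-up of the diagonal.

Now let $y_\pm$ be at small $h_0$-distance $\Delta>0$. The path that rises vertically to height $\Delta$, crosses, and descends gives $d_\epsilon\leq2r(\Delta)+C\Delta^\kappa$. If a minimizing geodesic between the points $(\epsilon,y_\pm)$ reaches height $x_1$, then $d_\epsilon\geq2r(x_1)$, so $x_1\leq C\Delta$. Hence it is a segment of a short geodesic with $\delta\leq C\Delta$, and $\delta\geq c\Delta$ by \eqref{eq_short}. As $\epsilon\to0$, a subsequence converges to a short geodesic from $y_-$ to $y_+$ with $L=d_g(y_-,y_+)$. There is only one such short geodesic.

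These bounds also give $2r(c\Delta)\leq d_g\leq2r(\Delta)+C\Delta^\kappa$, which determines $\alpha$.
\end{proof}

\section{Linearizing the problem}

For a tangential symmetric tensor $k=k_{ij}(x,y)\,dy^idy^j$, write $Ik$ for the X-ray transform of $x^{-\alpha}k$ over unit speed $g$-geodesics. On a short geodesic,
\begin{equation}\label{eq_xray}
Ik(\gamma)=\int x^{\kappa-2}k(\dot y,\dot y)\,dt=\int_0^\pi\beta^{-1}\mu^\kappa\sin^{2/\alpha}\theta\;k(\nu^\sharp,\nu^\sharp)\,d\theta .
\end{equation}
Below, $|k|$ and $|\partial k|$ refer to the components $k_{ij}$ and their $(x,y)$-derivatives. We call $k$ \emph{flat} if all of its derivatives are $O(x^\infty)$.

\begin{proposition}\label{prop_quadratic}
Suppose $d_g=d_{g'}$ on $U\times U$. Then $\alpha=\alpha'$, and $k=h'-h$ is flat over compact subsets of $U$. For short $g$-geodesics $\gamma$ starting in such a subset,
\begin{equation}\label{eq_quadratic}
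0\leq Ik(\gamma)\leq C\delta^\kappa\sup_\gamma\big(|k|+|\partial k|\big)^2 .
\end{equation}
\end{proposition}

It will be important that the supremum is taken over $\gamma$ only.

\begin{proof}
Lemma \ref{lem_short} gives $\alpha=\alpha'$. Use $\gamma$ as a competitor for $d_{g'}$. Since $\sqrt{1+u}\leq1+u/2$, we get $d_{g'}(y_-,y_+)\leq L(\gamma)+\frac12Ik(\gamma)$. As $L(\gamma)=d_g(y_-,y_+)$, this shows $Ik\geq0$ on short $g$-geodesics. By symmetry, $I'k\leq0$ on short $g'$-geodesics.

Suppose $k=x^mk_m(y)+O(x^{m+1})$ over $U$, with $m\geq0$. By \eqref{eq_short} and \eqref{eq_xray}, $\delta^{-m-\kappa}Ik$ tends to a positive multiple of $k_m(\nu_-^\sharp,\nu_-^\sharp)$ as $\delta\to0$. So $k_m\geq0$. Likewise $k_m\leq0$, and by induction $k$ is flat.

Let $\gamma'$ be the short $g'$-geodesic with the same endpoints as $\gamma$. By Lemma \ref{lem_short} and \eqref{eq_firstvar}, it has the same $\eta_-$. Since $h_0=h_0'$, the two geodesics solve \eqref{eq_thetaflow} and its primed version with the same initial values.

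Let $e=\sup_\gamma(|k|+|\partial k|)$. The primed system is uniformly Lipschitz in $(\log\mu,y,\nu)$, and $\gamma$ solves it with error $O(e)$. By Gr\"onwall's inequality, the values of $(\log\mu,y,\nu)$ on $\gamma$ and $\gamma'$ differ by $O(e)$ for each $\theta$. Taylor's formula then gives $|k(\gamma'(\theta))-k(\gamma(\theta))|\leq Ce^2$. In the last integral of \eqref{eq_xray}, the coefficients of $k_{ij}$ for $\gamma$ and $\gamma'$ are $O(\delta^\kappa)$ and differ by $O(\delta^\kappa e)$. Hence
\[
0\leq Ik(\gamma)\leq Ik(\gamma)-I'k(\gamma')\leq C\delta^\kappa e^2.\qedhere
\]
\end{proof}

\section{A convex weight}

Sections 5--9 concern the single metric $g$. Choose coordinates $y$ centered at a boundary point, with $h_0=dy^2$ at that point. For a small $R>0$, define
\[
\phi=R^2-|y|^2,\qquad\rho=\log(x/\phi),\qquad\Omega=\{|y|<R,\ x>0,\ \rho<4\}.
\]
Each set $\{\rho<t\}$ is the interior part of a neighborhood of our boundary point.

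\subsection{Uniform charts}

For $p\in\Omega$ with $\rho_p\leq3$, the \emph{chart at $p$} is
\[
z=(z^0,\mathbf z)=\big(\rho-\rho_p,\ (y-y_p)/x_p\big).
\]
It is defined on all of $\Omega$. Indices $a,b,c$ run from $0$ to $n-1$, and $i,j$ from $1$ to $n-1$. All estimates below are uniform in $p$. Since $\phi(y)/\phi(y_p)=1-e^{\rho_p}(2y_p\cdot\mathbf z+x_p|\mathbf z|^2)$, we have
\begin{equation}\label{eq_charts}
G=(dz^0)^2+e^{-2z^0}d\mathbf z^2+O(R),\qquad\log(x/x_p)=z^0+O(R)
\end{equation}
in $C^\infty(\{|z|\leq1\})$.

Parametrize $g$-geodesics with constant $G$-speed. The Euler--Lagrange equation of $\int x^\kappa|\dot\gamma|_G\,dt$ is
\begin{equation}\label{eq_spray}
\frac d{dt}(x^\kappa\dot z^c)=-x^\kappa\Gamma^c_{ab}\dot z^a\dot z^b,\qquad\Gamma^c_{ab}={}^G\Gamma^c_{ab}-\kappa G_{ab}(\nabla^G\log x)^c .
\end{equation}
Vertical lines are geodesics, so $\Gamma^i_{00}=0$. For a one-form $v$, define $(Dv)_{ab}=\frac12(\partial_av_b+\partial_bv_a)-\Gamma^c_{ab}v_c$. Then
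\begin{equation}\label{eq_potential}
\frac d{dt}\big(x^\kappa v(\dot\gamma)\big)=x^\kappa Dv(\dot\gamma,\dot\gamma).
\end{equation}

\subsection{Almost tangent geodesics}

Let $\rho_p\leq2$. In the chart at $p$, let $\gamma(z,\lambda,\omega,t)$ solve \eqref{eq_spray} with initial point $z$ and velocity $(\lambda,\omega)$. Here $\omega\in S^{n-2}$ and $|z|,|\lambda|\leq c_0$.

\begin{lemma}\label{lem_convex}
If $R$ and $c_0$ are small, then $\gamma$ stays in $\{\rho<3\}$ for all $t\in\R$, and
\[
\rho(\gamma(t))\leq\rho(\gamma(0))+C\lambda^2-c\min(t^2,|t|).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq_charts} and \eqref{eq_spray} in the chart at $\gamma(t)$. As long as $\rho\leq3$, this gives $\ddot\rho=-\frac\alpha2(|\dot\gamma|_G^2-\dot\rho^2)+O(R)$. The speed is close to $1$, so $\ddot\rho\leq-\alpha/4$ whenever $|\dot\rho|\leq1/2$. Hence $\dot\rho\leq\max(\lambda-\alpha t/4,-1/2)$ for $t\geq0$. Integrate, and argue in the same way for $t\leq0$. For small $c_0$ the resulting bound keeps $\rho$ below $3$.
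\end{proof}

Call a smooth function of $(z,\lambda,\omega,t)$ \emph{tame} if it and each of its derivatives are $O(e^{C|t|})$, uniformly in $p$, with $C$ depending on the derivative.

\begin{lemma}\label{lem_fields}
The coordinates of $\gamma$, and all real powers of $x(\gamma)/x_p$, are tame. For $t\neq0$, there are vector fields
\[
T_a=\partial_{z^a}+m_a^t\partial_t+t^{-1}\big(m_a^\lambda\partial_\lambda+m_a^\omega\cdot\partial_\omega\big)
\]
with tame $m_a^t,m_a^\lambda,m_a^\omega$ such that $T_a\gamma=0$. Moreover, $m_i^\lambda=\lambda m_i^1+tm_i^2$ with $m_i^1,m_i^2$ tame.
\end{lemma}

\begin{proof}
Cover $\gamma$ by charts centered at equally spaced times. The flow from one chart to the next has uniformly bounded derivatives. By the chain rule, a composition of $O(1+|t|)$ such maps has exponentially bounded derivatives. The change from the chart at $\gamma(t)$ to the chart at $p$ is affine, with coefficients $O(e^{C|t|})$. This proves the first claim.

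The matrix $\mathcal M=(\partial_t\gamma,\ t^{-1}\partial_\lambda\gamma,\ t^{-1}\partial_\omega\gamma)$ is smooth across $t=0$ and tame. To bound its inverse, use the metric $x_p^{-2\kappa}g=(x/x_p)^{2\kappa}G$. At $\gamma(t)$, this is comparable to the Euclidean metric of the chart within a factor $Ce^{C|t|}$. Vary $(\lambda,\omega)$ in a unit direction. The normal component of the variation is a Jacobi field vanishing at $t=0$, whose initial derivative is bounded below. As the curvature is negative, its length is at least $c\min(|t|,1)$. It follows that $|\mathcal M^{-1}|\leq Ce^{C|t|}$, so $\mathcal M^{-1}$ is tame. Set $(m_a^t,m_a^\lambda,m_a^\omega)=-\mathcal M^{-1}\partial_{z^a}\gamma$.

At $t=\lambda=0$, the vectors $\partial_{z^i}\gamma$, $\partial_t\gamma$, and $t^{-1}\partial_\omega\gamma$ have no $z^0$ component, whereas $t^{-1}\partial_\lambda\gamma=(1,0)$. So $m_i^\lambda$ vanishes there, and Taylor's formula gives the last claim.
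\end{proof}

\section{The rescaled X-ray transform}

Let $\tau$ be large and $\hbar=\tau^{-1/2}$. Rescale the chart at $p$ parabolically:
\[
z^0=\hbar^2Z^0,\qquad\mathbf z=\hbar\mathbf Z,\qquad t=\hbar s,\qquad\lambda=\hbar\ell .
\]
Then $e^{\tau\rho}=e^{\tau\rho_p}e^{Z^0}$, and the initial velocity $\partial_s\gamma$ is $V=(\ell,\omega)$. Let $B_j=\{|Z|<j\}$.

Until Section \ref{sec_iteration}, $\partial_a$, $\Gamma$, and $D$ refer to the coordinates $Z$. The rescaling leaves $\Gamma^0_{ij}$ unchanged in size and multiplies every other $\Gamma^c_{ab}$ by a positive power of $\hbar$. So, in $C^\infty$ on any fixed ball,
\begin{equation}\label{eq_rescaled}
x/x_p=1+O(\hbar),\quad\Gamma^0_{ij}=Q_{ij}+O(\hbar),\quad\Gamma^i_{00}=0,\quad\text{all other }\Gamma^c_{ab}=O(\hbar).
\end{equation}
Here $Q=\frac\alpha2\mathrm{Id}+O(R)$ is a constant positive definite matrix depending on $p$. Consequently,
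\begin{equation}\label{eq_parabola}
\gamma=Z+sV-\big(\tfrac12s^2Q(\omega,\omega),0\big)+O(\hbar)
\end{equation}
in $C^\infty$ on bounded sets of $(Z,\ell,\omega,s)$. For $Z$ bounded, $|\ell|\leq1$, and \emph{all} $s$, Lemma \ref{lem_convex} gives
\begin{equation}\label{eq_descent}
Z^0(\gamma(s))\leq Z^0(\gamma(0))+C-c|s| .
\end{equation}

For a flat tangential tensor $k$ on $\Omega$, set
\[
f=(x_p/x)^2k_{ij}\,dZ^idZ^j,\qquad w=(x/x_p)^\kappa,
\]
and define
\begin{equation}\label{eq_J}
J_pk(Z,\ell,\omega)=\int_\R w(\gamma)\,f(\partial_s\gamma,\partial_s\gamma)\,ds=\hbar^{-1}x_p^{-\kappa}\,|\dot\gamma|_G\,Ik(\gamma).
\end{equation}
Let $\mathcal K=\overline{B_3}\times[-1,1]\times S^{n-2}$, and fix an integer $K>4+n/2$. The next three sections prove the following Carleman estimate.

\begin{theorem}\label{thm_carleman}
There are $C,\tau_0$ such that, for all $\tau\geq\tau_0$ and all flat tangential tensors $k$ on $\Omega$ supported in $\{\rho\leq1\}$,
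\begin{equation}\label{eq_carleman}
\sup_\Omega e^{-\tau\rho}|k|\leq C\sup_{\rho_p\leq2}e^{-\tau\rho_p}\|J_pk\|_{C^K(\mathcal K)}.
\end{equation}
\end{theorem}

Denote the supremum on the left of \eqref{eq_carleman} by $N_0$ and the one on the right by $E$. Flatness makes $N_0$ finite. In what follows $\tau$ is large, and constants are independent of $\tau$, $p$, and $k$.

\section{The averaged transform}

Fix $\psi\in C_c^\infty((-1,1))$, nonnegative and positive on $[-\frac12,\frac12]$. Fix $\chi\in C_c^\infty((-8,8))$ equal to $1$ on $[-7,7]$. On $B_3$, define
\[
Af(Z)=\int\psi(\ell)\,J_pk(Z,\ell,\omega)\,V\otimes V\,d\ell\,d\omega .
\]
Then $\|Af\|_{C^K(B_3)}\leq Ce^{\tau\rho_p}E$. Split $A=A_{\mathrm{near}}+A_{\mathrm{far}}$ by inserting $\chi(s)$ and $1-\chi(s)$ in \eqref{eq_J}.

\subsection{The far part}

The operator $A_{\mathrm{far}}$ sees all of the layers between $p$ and the boundary. The point is that no derivatives of $k$ are needed to control it.

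\begin{lemma}\label{lem_far}
$\|A_{\mathrm{far}}f\|_{C^K(B_3)}\leq Ce^{\tau\rho_p}N_0$.
\end{lemma}

\begin{proof}
In the rescaled variables, the vector fields of Lemma \ref{lem_fields} are
\begin{align*}
\hbar^2T_0&=\partial_{Z^0}+\hbar m_0^t\partial_s+s^{-1}m_0^\lambda\partial_\ell+\hbar s^{-1}m_0^\omega\cdot\partial_\omega,\\
\hbar T_i&=\partial_{Z^i}+m_i^t\partial_s+(s^{-1}\ell m_i^1+m_i^2)\partial_\ell+s^{-1}m_i^\omega\cdot\partial_\omega .
\end{align*}
Write them as $\partial_{Z^a}+W_a$, where $W_a$ is a vector field in $(s,\ell,\omega)$. For $|s|\geq1$ and $|\ell|\leq1$, each derivative of the coefficients of $W_a$ is $O(e^{C\hbar|s|})$.

The components of $A_{\mathrm{far}}f$ are sums of integrals $\int\mathsf a\,k_{ij}(\gamma)\,ds\,d\ell\,d\omega$. The amplitude $\mathsf a$ is supported in $\{|s|\geq7,\ \ell\in\operatorname{supp}\psi\}$ and obeys the same bounds. Since $\partial_{Z^a}+W_a$ annihilates $k_{ij}(\gamma)$, integration by parts shows that applying $\partial_{Z^a}$ to the integral replaces $\mathsf a$ by $\partial_{Z^a}\mathsf a+\dv(\mathsf aW_a)$. This is an amplitude of the same kind.

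Finally, $|k(\gamma(s))|\leq Ce^{\tau\rho_p}N_0e^{-c|s|}$ by \eqref{eq_descent}. After at most $K$ differentiations the integrand is therefore $O(e^{\tau\rho_p}N_0e^{-c|s|/2})$, provided $\hbar$ is small.
\end{proof}

\subsection{The near part}

The operator $A_{\mathrm{near}}$ is elliptic modulo potential tensors. This is the step that requires $n\geq3$.

\begin{lemma}\label{lem_near}
For $\rho_p\leq2$, there is a decomposition $f=u+Dv$ on $\overline{B_1}$, with $u$ and $v$ smooth, such that
\[
\|u\|_{C^3(B_1)}+\|v\|_{L^2(B_1)}\leq Ce^{\tau\rho_p}(E+N_0).
\]
\end{lemma}

\begin{proof}
For $|s|\leq8$, the curves issuing from $B_3$ stay in $B_{50}$. Write $\gamma=Z+s\Theta$. The map $(s,\ell,\omega)\mapsto(\varrho,\vartheta)=(s|\Theta|,\Theta/|\Theta|)$ is an embedding into $\R\times S^{n-1}$ for the parabolas in \eqref{eq_parabola}, and hence also for small $\hbar$. Thus
\[
A_{\mathrm{near}}f(Z)=\int\mathsf b(Z,\varrho,\vartheta)f(Z+\varrho\vartheta)\,d\varrho\,d\vartheta,
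\]
where $\mathsf b$ is bounded in $C^\infty$ and has bounded support. An operator of this form is a classical pseudodifferential operator of order $-1$, with seminorms controlled by those of $\mathsf b$; see \cite{FSU}. On an arbitrary symmetric tensor $u$, its principal symbol at $\zeta\neq0$ is
\[
2\pi w(Z)\int\delta_0(V\cdot\zeta)\,\psi(\ell)\,u(V,V)\,V\otimes V\,d\ell\,d\omega,
\]
where $\delta_0$ is the Dirac mass.

Suppose this vanishes. Pairing with $\overline u$ shows that $u(V,V)=0$ for all $V\in\zeta^\perp$ with $|V^0|<\frac12|\mathbf V|$. These $V$ form an open subset of $\zeta^\perp$, which is nonempty because $n\geq3$. So $u$ vanishes on $\zeta^\perp\times\zeta^\perp$. If also $u\zeta=0$, then $u=0$. Therefore $(A_{\mathrm{near}},\dv)$, with $\dv$ the Euclidean divergence, is an overdetermined elliptic system, uniformly in $p$ and $\hbar$. A left parametrix gives
\begin{equation}\label{eq_elliptic}
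\|u\|_{H^{K-1}(B_1)}\leq C\big(\|A_{\mathrm{near}}u\|_{H^K(B_2)}+\|\dv u\|_{H^{K-2}(B_2)}+\|u\|_{L^2(B_{50})}\big).
\end{equation}

The operator $\dv D$ is also uniformly elliptic, with symbol $-\frac12(|\zeta|^2+\zeta\otimes\zeta)$. Let $P$ be a parametrix for it. Take $\chi_1\in C_c^\infty(B_3)$ equal to $1$ near $\overline{B_2}$, and $\chi_2\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Set
\[
v=\chi_1P\dv(\chi_2f),\qquad u=f-Dv .
\]
Then $\|v\|_{H^1}$, $\|u\|_{L^2(B_{50})}$, and $\|\dv u\|_{H^{K-2}(B_2)}$ are all bounded by $C\|f\|_{L^2(B_{50})}\leq Ce^{\tau\rho_p}N_0$.

For $7\leq|s|\leq8$, the curves issuing from $B_3$ lie outside $B_3$. So \eqref{eq_potential} gives $A_{\mathrm{near}}Dv=0$ on $B_3$, and $A_{\mathrm{near}}u=Af-A_{\mathrm{far}}f$ there. Conclude using \eqref{eq_elliptic}, Lemma \ref{lem_far}, and Sobolev embedding.
\end{proof}

\section{The normal gauge}

Lemma \ref{lem_near} controls derivatives of $f$ only modulo potential tensors. We remove this ambiguity using the fact that $f_{0a}=0$. In the coordinates $(\rho,y)$, let $X_0=\hbar^2\partial_\rho$ and $X_i=\hbar x\partial_{y^i}$. In any rescaled chart, $X_0=\partial_0$ and $X_i=(x/x_p)\partial_i$. Define
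\[
N_1=\sum_a\sup_\Omega e^{-\tau\rho}\big(|X_ak|+|X_0X_ak|\big),
\]
where the derivatives act on the components $k_{ij}$. It is finite because $k$ is flat.

\begin{lemma}\label{lem_gauge}
$N_1\leq C(E+N_0)$.
\end{lemma}

\begin{proof}
Let $S=E+N_0$, and fix $p$ with $\rho_p\leq1$. Take $f,u,v$ from Lemma \ref{lem_near} and divide them by $e^{\tau\rho_p}$. All norms below are on $B_1$. We have
\[
\|u\|_{C^3}+\|v\|_{L^2}\leq CS,\qquad\|f\|_{C^1}+\|\partial_0f\|_{C^1}\leq C(S+N_1).
\]
Put $\mathsf s_{ab}=\frac12(\partial_av_b+\partial_bv_a)=f_{ab}-u_{ab}+\Gamma^c_{ab}v_c$. We draw three estimates from the identity
\begin{equation}\label{eq_prolong}
\partial_a\partial_bv_c=\partial_a\mathsf s_{bc}+\partial_b\mathsf s_{ac}-\partial_c\mathsf s_{ab}.
\end{equation}
First, $\|v\|_{C^2}\leq C(S+N_1+\|v\|_{C^1})$. Interpolating $C^1$ between $C^2$ and $L^2$, we get
\begin{equation}\label{eq_v1}
\|v\|_{C^2}\leq C(S+N_1).
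\end{equation}
Second, if one of $a,b,c$ is $0$, then $f$ enters \eqref{eq_prolong} only through $\partial_0f$, since $f_{0a}=0$. Hence
\begin{equation}\label{eq_v2}
\|\partial_a\partial_bv_c\|_{C^1}\leq C(S+N_1)\qquad\text{if }0\in\{a,b,c\}.
\end{equation}
Third, $\partial_0^2v_0=\partial_0(\Gamma^0_{00}v_0-u_{00})$, so \eqref{eq_rescaled} and \eqref{eq_v1} give
\begin{equation}\label{eq_v3}
\|\partial_0^2v_0\|_{C^1}\leq C(S+\hbar N_1).
\end{equation}

Now consider the Saint-Venant operator
\[
(\mathcal Wu)_{ij}=\partial_0^2u_{ij}+\partial_i\partial_ju_{00}-\partial_0\partial_iu_{0j}-\partial_0\partial_ju_{0i}.
\]
It annihilates $\mathsf s$, and $\mathcal Wf=\partial_0^2f$. Thus $\partial_0^2f=\mathcal Wu-\mathcal W(\Gamma v)$. The terms of $\mathcal W(\Gamma v)$ in which $\Gamma$ is differentiated are $O(\hbar\|v\|_{C^2})$ in $C^1$, by \eqref{eq_rescaled}. Because $\Gamma^i_{00}=0$, the remaining terms are
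\[
\Gamma^c_{ij}\partial_0^2v_c+\Gamma^0_{00}\partial_i\partial_jv_0-\Gamma^c_{0j}\partial_0\partial_iv_c-\Gamma^c_{0i}\partial_0\partial_jv_c .
\]
The term $\Gamma^0_{ij}\partial_0^2v_0$ is controlled by \eqref{eq_v3}. Every other term has an $O(\hbar)$ coefficient and is covered by \eqref{eq_v2}. Therefore $\|\partial_0^2f\|_{C^1}\leq C(S+\hbar N_1)$.

Since $x/x_p=1+O(\hbar)$ in $C^\infty(B_1)$ and $p$ is arbitrary, this gives
\[
\sup e^{-\tau\rho}|X_0^2X_ak|\leq C(S+\hbar N_1).
\]
For any flat $F$, integration from $\rho=-\infty$ shows that $\sup e^{-\tau\rho}|F|\leq\sup e^{-\tau\rho}|X_0F|$. Applying this twice yields $N_1\leq C(S+\hbar N_1)$. For small $\hbar$ the last term can be absorbed.
\end{proof}

\section{The model problem}

Lemma \ref{lem_gauge} provides compactness. This reduces the Carleman estimate to a uniqueness statement for integrals over parabolas.

\begin{proof}[Proof of Theorem \ref{thm_carleman}]
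If the theorem fails, there are sequences $\tau\to\infty$ and $k$ with $N_0=1$ and $E\to0$. Choose points $p$ with $e^{-\tau\rho_p}|k(p)|\geq1/2$. Necessarily $\rho_p\leq1$.

In the rescaled chart at $p$, the functions $e^{-\tau\rho_p}k_{ij}$ are bounded by $e^{Z^0}$. By Lemma \ref{lem_gauge}, they are bounded in $C^1$ on every ball. Pass to a subsequence along which they converge locally uniformly, and along which $Q$ converges. The limit $k^\infty$ is continuous on $\R^n$, with $|k^\infty|\leq e^{Z^0}$ and $k^\infty(0)\neq0$.

Fix $Z\in\R^n$ and $\omega\in S^{n-2}$, and let $q$ be the point with coordinates $Z$. Eventually $\rho_q\leq2$. The data $(Z,0,\omega)$ at $p$ and $(0,0,\omega)$ at $q$ define the same geodesic. So \eqref{eq_J} gives
\[
e^{-\tau\rho_p}|J_pk(Z,0,\omega)|=e^{Z^0}(x_p/x_q)^{1-\kappa}\,e^{-\tau\rho_q}|J_qk(0,0,\omega)|\to0 .
\]
By \eqref{eq_descent}, the integrand on the left is dominated by $Ce^{-c|s|/2}$. We may thus pass to the limit using \eqref{eq_parabola}. With $F=e^{-Z^0}k^\infty(\omega,\omega)$ and $Q_\omega=Q(\omega,\omega)>0$, the result is
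\[
\int_\R e^{-Q_\omega s^2/2}\,F\big(Z^0-\tfrac12Q_\omega s^2,\ \mathbf Z+s\omega\big)\,ds=0\qquad\text{for all }Z .
\]
This says that the bounded function $F$ satisfies $F*\mathfrak m=0$, where $\mathfrak m$ is a finite measure with Fourier transform
\[
\widehat{\mathfrak m}(\zeta_0,\boldsymbol\zeta)=\left(\frac{2\pi}{Q_\omega(1+i\zeta_0)}\right)^{1/2}\exp\left(-\frac{(\omega\cdot\boldsymbol\zeta)^2}{2Q_\omega(1+i\zeta_0)}\right).
\]
This function is smooth and never zero. So every function whose Fourier transform lies in $C_c^\infty$ is the convolution of $\mathfrak m$ with a Schwartz function, and its convolution with $F$ vanishes. It follows that $F=0$. As $\omega$ is arbitrary, $k^\infty=0$, which is a contradiction.
\end{proof}

\section{Iterating away the error}\label{sec_iteration}

We now combine the Carleman estimate with the quadratic estimate \eqref{eq_quadratic}.

\begin{proof}[Proof of Theorem \ref{thm_local}]
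Let $k=h'-h$, which is flat by Proposition \ref{prop_quadratic}. Center the coordinates at any point of $U$, and take $R\leq1/4$ small, with $\{|y|\leq2R\}\subset U$. For $t\leq0$ and $\tau>0$, define
\[
m(t)=\sup_{\rho\leq t}|k|,\qquad\Phi(\tau)=\max\Big(1,\ \sup_{\rho\leq0}e^{-\tau\rho}|k|\Big)<\infty .
\]
We shall show that, for $\tau\geq\tau_0$,
\begin{equation}\label{eq_moser}
\Phi(\tau)\leq C\tau^{1/2}\,\Phi(2\tau/3)^{3/2}.
\end{equation}

First we bound $\partial k$ without enlarging the region. Extend $k$ by zero to $x\leq0$; the extension is smooth. If $\rho(x,y)\leq t\leq0$, consider the cone
\[
\{(x-u,\tilde y):\ |\tilde y-y|\leq u\leq R\}.
\]
On it, $e^t\phi(\tilde y)\geq e^t\phi(y)-u\geq x-u$. So every point of the cone has $\rho\leq t$ or nonpositive height, and $|k|\leq m(t)$ there. The cone has a fixed shape and $k$ is bounded in $C^8$. By interpolation,
\begin{equation}\label{eq_interp}
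\sup_{\rho\leq t}\big(|k|+|\partial k|\big)\leq Cm(t)^{7/8}.
\end{equation}

Let $\tilde k=\chi_0(\rho)k$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,0]$, and vanishes on $[1,\infty)$. This tensor is flat on $\Omega$. In the unscaled variables, $\hbar J_p\tilde k$ is the $t$-integral of $\tilde k(\gamma)$ against a tame function. By Lemma \ref{lem_convex}, $x(\gamma(t))\leq Ce^{-c|t|}$, so flatness beats the exponential growth of every derivative. Hence, uniformly in $p$ and $\tau$,
\begin{equation}\label{eq_apriori}
\|\hbar J_p\tilde k\|_{C^{7K}(\mathcal K)}\leq C .
\end{equation}

By \eqref{eq_descent}, the geodesics parametrized by $\mathcal K$ lie in $\{\rho\leq t_p\}$, where $t_p=\rho_p+C_1/\tau$. They start at height comparable to $x_p$ with $\sin\theta\geq1/2$. So they are short, and their $\delta$ is comparable to $x_p$.

Suppose $t_p\leq0$. Then $\tilde k=k$ on these geodesics, and \eqref{eq_J}, \eqref{eq_quadratic}, and \eqref{eq_interp} give $|\hbar J_p\tilde k|\leq Cm(t_p)^{7/4}$ on $\mathcal K$. Interpolating with \eqref{eq_apriori},
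\[
\|\hbar J_p\tilde k\|_{C^K(\mathcal K)}\leq Cm(t_p)^{3/2}\leq C\big(\Phi(2\tau/3)e^{2\tau t_p/3}\big)^{3/2}\leq C\,\Phi(2\tau/3)^{3/2}e^{\tau\rho_p}.
\]
If instead $t_p>0$, then $e^{\tau\rho_p}\geq e^{-C_1}$, and the final bound follows from \eqref{eq_apriori} alone. Theorem \ref{thm_carleman}, applied to $\tilde k$, now gives \eqref{eq_moser}.

Let $\tau_j=(3/2)^j\tau_0$. Taking logarithms in \eqref{eq_moser},
\[
\frac{\log\Phi(\tau_j)}{\tau_j}\leq\frac{\log\Phi(\tau_{j-1})}{\tau_{j-1}}+\frac{\log(C\tau_j^{1/2})}{\tau_j}.
\]
The last terms are summable, so $\Phi(\tau_j)\leq e^{\Lambda\tau_j}$ for some $\Lambda\geq 0$ and all $j$. Thus $|k|\leq e^{\tau_j(\rho+\Lambda)}$ on $\{\rho\leq0\}$. Letting $j\to\infty$ shows that $k=0$ on $\{x<e^{-\Lambda}\phi(y)\}$, which is a neighborhood of the chosen point.
\end{proof}

The scalar form of the argument removes the evenness hypothesis from the local injectivity theorem of \cite{EG}, for smooth functions.

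\begin{corollary}
Let $n\geq3$ and $F\in C^\infty(M)$, with $F|_{\partial M}=0$ if $\alpha=2$. If $F$ integrates to zero over all short geodesics with endpoints in $U$, then $F=0$ near $U$.
\end{corollary}

\begin{proof}
The integrals are $\int_0^\pi x^\kappa F\,(\beta\sin\theta)^{-1}d\theta$. By \eqref{eq_short}, the Taylor coefficients of $F$ over $U$ vanish one after another. Define $J_pF=\int wF\,ds$, and define $A$ without the factor $V\otimes V$. Then $A_{\mathrm{near}}$ is elliptic by itself. With Lemma \ref{lem_far}, this gives $\|F\|_{C^1(B_1)}\leq Ce^{\tau\rho_p}(E+N_0)$ in place of Lemma \ref{lem_gauge}. The model problem is unchanged, so \eqref{eq_carleman} holds for functions. Apply it to $\chi_0(\rho)F$, whose transform vanishes when $t_p\leq0$. We obtain $|F|\leq C\tau^{1/2}e^{\tau\rho}$ on $\{\rho\leq0\}$. Let $\tau\to\infty$.
\end{proof}

\section{Continuation into the interior}

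Once the metrics agree in a collar, the singularity at the boundary plays no further role. We continue inward by the layer stripping method of \cite{UV} \cite{SUV21}, using the following local result.

\begin{theorem}\label{thm_suv}\cite[Theorem 1.1]{SUV21}
Let $g,\tilde g$ be smooth metrics on a manifold with boundary of dimension at least $3$, and let the boundary be strictly convex for both at $q$. If their distance functions agree on pairs of boundary points near $q$, then $g$ and $\tilde g$ are isometric near $q$, by a map fixing the boundary pointwise.
\end{theorem}

\subsection{Lens rigidity}

\begin{proof}[Proof of Theorem \ref{thm_lens}]
When $|\eta_-|$ is large, the geodesics of both metrics are short. So $d_g=d_{g'}$ near the diagonal, by Lemma \ref{lem_short}. By Theorem \ref{thm_local} and compactness, the identification $\Psi_0$ of the collars is an isometry near $\partial M$.

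Let $O_t=\{\varphi>t\}$. Call a geodesic ray \emph{outward} if it starts in $O_{t_0}$ with $d\varphi(\dot\gamma)\geq0$. Along such a ray $\varphi$ increases, since its second derivative is positive at critical points. The ray leaves every compact set, because $e^{C\varphi}$ is strictly convex on any given compact subset of $O_{t_0}$ for large $C$. Hence it reaches $\partial M$. In particular, $\Psi_0$ has at most one extension to a local isometry $\Psi:O_t\to(M')^\circ$, for $t\geq t_0$.

Let $t_*$ be the infimum of those $t\geq t_0$ for which the extension exists. Then $\Psi$ is defined on $O_{t_*}$. Suppose $t_*>t_0$. Let $(q,u)$ be normal coordinates at the compact hypersurface $\Sigma=\{\varphi=t_*\}$, with $u>0$ in $O_{t_*}$. The curves $u\mapsto\Psi(q,u)$ are $g'$-geodesics. They stay away from $\partial M'$ as $u\to0$: by completeness if $\alpha=2$, and because the curvature is bounded along them if $\alpha<2$. Prolonging them extends $\Psi$ smoothly across $\Sigma$. Near $\Sigma$, we obtain a metric $\tilde g=\Psi^*g'$ that equals $g$ for $u\geq0$ and has $(q,u)$ as normal coordinates.

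Take nearby points $q_\pm\in\Sigma$. The short $g$-segment between them lies in $\{u\leq0\}$, and its two prolongations are outward rays. Let $\gamma$ be the whole geodesic, and let $\gamma'$ be the $g'$-geodesic with the same lens datum. Parametrize both by arclength so that $\sigma-r(x)\to0$ at entry. Then $\sigma+r(x)\to L$ at exit for both. Therefore $\Psi\circ\gamma=\gamma'$ near both ends, and hence along both prolongations. So $\gamma'$ joins $\Psi(q_-)$ to $\Psi(q_+)$ by a segment of length $\dist_g(q_-,q_+)$. This segment is minimizing when $q_\pm$ are close enough.

Thus $g$ and $\tilde g$ satisfy the hypotheses of Theorem \ref{thm_suv} on $\{u\leq0\}$, at every point of $\Sigma$. The resulting isometries preserve normal coordinates, so $\tilde g=g$ near $\Sigma$. This contradicts the definition of $t_*$. Hence $t_*=t_0$.

Next suppose $\Psi(p_1)=\Psi(p_2)$. Two closed half-spaces have a unit vector in common, so there are outward rays from $p_1$ and $p_2$ with the same image, as parametrized curves. They end in the collar, where $\Psi$ is injective. So they coincide and $p_1=p_2$. This proves (1).

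If $\{\varphi\leq t_0\}=\{o\}$, then $\Psi$ is Lipschitz near $o$ and extends continuously to $M$. Since $\Psi$ is open and injective on $M\setminus\{o\}$, the point $o'=\Psi(o)$ is not in $\Psi(M\setminus\{o\})$, and in particular it is interior. The set $\Psi(M\setminus\{o\})$ is open and closed in the connected set $M'\setminus\{o'\}$. So $\Psi$ is a bijection. It preserves distances, and the Myers--Steenrod theorem shows that it is a smooth isometry at $o$ as well.

Finally, let $\varphi_0$ be strictly convex on $M^\circ$. The function $-r(x)$ is convex in the collar. Set $\varphi=\varphi_0+H(-r(x))$, where $H$ is smooth, convex, and nondecreasing, the second term vanishes for $x\geq x_0/2$, and $H$ grows fast enough that $\varphi\to+\infty$ at $\partial M$. All critical points of $\varphi$ are nondegenerate minima. Their basins under the gradient flow are open and cover $M^\circ$, so there is exactly one. Take $t_0=\min\varphi$.
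\end{proof}

For an isotropic planet, the theorem reads as follows.

\begin{corollary}
Let $n\geq3$ and $\alpha\in(0,2)$. Let $c,c'$ be sound speeds on the unit ball of $\R^n$, each equal to $(1-|z|^2)^{\alpha/2}$ times a positive smooth function on the closed ball. Suppose that the radial derivative of $|z|/c$ is positive for $0<|z|<1$. If $c^{-2}dz^2$ and $(c')^{-2}dz^2$ have the same lens data, then $c=c'$.
\end{corollary}

\begin{proof}
This Herglotz condition says that the spheres $|z|=\mathrm{const}$ are strictly convex for $c^{-2}dz^2$. Apply Theorem \ref{thm_lens} with $\varphi=-\log(1-|z|^2)$ and $t_0=0$. The map $\Psi$ is conformal and fixes the boundary, so it is the identity by Liouville's theorem.
\end{proof}

\subsection{Boundary rigidity}

\begin{proof}[Proof of Theorem \ref{thm_distance}]
By Theorem \ref{thm_lens}, it suffices to show $\mathcal L_g\subset\mathcal L_{g'}$. Take $(y_-,\eta_-,y_+,\eta_+,L)\in\mathcal L_g$ and put $P=(y_-,y_+)$. Since $g$-geodesics minimize, $d_g(P)=L$. In particular $y_-\neq y_+$. By simplicity and \eqref{eq_firstvar}, $d_g$ is smooth near $P$, with differential $\eta_+\cdot dy_+-\eta_-\cdot dy_-$ at $P$.

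The functions $d'_\epsilon$ decrease to $d_g$, uniformly near $P$ by Dini's theorem. Hence $d'_\epsilon-d_g+|\cdot-P|^2$ has local minima at points $P_\epsilon\to P$. Let $c_\epsilon$ be a minimizing $g'$-geodesic between the two points of $\partial M'_\epsilon$ given by $P_\epsilon$. Varying its endpoints gives a smooth function touching $d'_\epsilon$ from above at $P_\epsilon$, while $d_g-|\cdot-P|^2$ touches it from below, up to a constant. The two differentials must agree. So the tangential momenta of $c_\epsilon$ at its ends converge to $\eta_\pm$.

By \eqref{eq_xflow}, the two ends of $c_\epsilon$ converge up to a small fixed height. The length of the part in between converges too, because $d'_\epsilon(P_\epsilon)\to L$. The limit is a $g'$-geodesic with the required lens datum.

It remains to check the hypotheses when $M$ is simply connected and nonpositively curved. The Cartan--Hadamard theorem applies to the convex manifolds $M_\epsilon$. It shows that all geodesics minimize and that the squared distance from a point is smooth and strictly convex. In particular, no geodesic is trapped.

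Consider a first-order variation of $\eta_-$ that fixes $y_-$ and $y_+$. By \eqref{eq_xflow}, it changes $y$ by $O(x^{1+\alpha/2})$ near either end. The corresponding normal Jacobi field then has length $O(x)$ at both ends. Its length is convex, so it vanishes identically, and the variation of $y$ at fixed small $x$ is zero. By \eqref{eq_xflow} again, so is the variation of $\eta_-$. Hence $g$ is simple.
\end{proof}

\begin{thebibliography}{dHIKM24}

\bibitem[CDS00]{CDS} C. Croke, N. Dairbekov, and V. Sharafutdinov, \emph{Local boundary rigidity of a compact Riemannian manifold with curvature bounded above}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[dHIKM24]{dHIKM} M. V. de Hoop, J. Ilmavirta, A. Kykk\"anen, and R. Mazzeo, \emph{Geometric inverse problems on gas giants}, arXiv:2403.05475.

\bibitem[EG21]{EG} N. Eptaminitakis and C. R. Graham, \emph{Local X-ray transform on asymptotically hyperbolic manifolds via projective compactification}, arXiv:2111.13631.

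\bibitem[FSU08]{FSU} B. Frigyik, P. Stefanov, and G. Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. 18 (2008).

\bibitem[GGSU19]{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov, and G. Uhlmann, \emph{X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds}, Ann. Inst. Fourier 69 (2019), 2857--2919.

\bibitem[GL91]{GL} C. R. Graham and J. M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).

\bibitem[GGJ22]{GGJ} Y. Guedes Bonthonneau, C. Guillarmou, and M. J\'ez\'equel, \emph{Scattering rigidity for analytic metrics}, arXiv:2201.02100.

\bibitem[HM26]{HM} T. Humbert and S. Mu\~noz-Thon, \emph{Boundary rigidity in a fixed conformal class for asymptotically hyperbolic manifolds}, arXiv:2606.25940.

\bibitem[IK26]{IK} J. Ilmavirta and A. Kykk\"anen, \emph{Boundary determination for a variable index gas giant manifold}, arXiv:2612.02845.

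\bibitem[IKS26]{IKS} J. Ilmavirta, A. Kykk\"anen, and E. Satukangas, \emph{Tomography of 1-forms on a gas giant}, arXiv:2602.10322.

\bibitem[Lef18]{Lef} T. Lefeuvre, \emph{Boundary rigidity of negatively-curved asymptotically hyperbolic surfaces}, arXiv:1805.05155.

\bibitem[Mos60]{Mos} J. Moser, \emph{A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations}, Comm. Pure Appl. Math. 13 (1960).

\bibitem[PR04]{PR} M. Porrati and R. Rabadan, \emph{Boundary rigidity and holography}, J. High Energy Phys. (2004).

\bibitem[SU09]{SU} P. Stefanov and G. Uhlmann, \emph{Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. 256 (2009).

\bibitem[SUV18]{SUV18} P. Stefanov, G. Uhlmann, and A. Vasy, \emph{Inverting the local geodesic X-ray transform on tensors}, J. Anal. Math. 136 (2018).

\bibitem[SUV21]{SUV21} P. Stefanov, G. Uhlmann, and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021), 1--95.

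\bibitem[UV16]{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. 205 (2016).

\bibitem[Vas20]{Vas} A. Vasy, \emph{A semiclassical approach to geometric X-ray transforms in the presence of convexity}, arXiv:2012.14307.

\bibitem[Yin26]{Yin} A. Yin, \emph{A transition calculus for 0-pseudodifferential operators with applications to gas giant geometry}, arXiv:2611.04191.

\end{thebibliography}

\end{document}
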